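\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title{Pair Correlations and Non-local Sampling\\ of Monotone Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

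\maketitle

\begin{abstract}
We study sampling from monotone spin systems on graphs of bounded degree, in regimes where spatial mixing may fail and the Glauber dynamics may be exponentially slow. We prove that every such system with a bounded number of vertex orbits can be sampled in polynomial time, for all values of the external field outside a set of arbitrarily small measure. No assumption is made on the temperature, or on the growth or expansion of the graph. This applies to the hard-core model on every vertex-transitive bipartite graph, and to the ferromagnetic Potts model in a positive field on every vertex-transitive graph. For systems without symmetry, we show that polynomial-time sampling is possible whenever the pair correlations of the Gibbs distribution are uniformly summable at nearby fields. This hypothesis involves no boundary conditions and no pinnings. If it holds at all fields, then every heat-bath block dynamics mixes in polynomial time. Our sampler runs $O(\log n)$ steps of a non-local Markov chain, which finds the correct phase, and then finishes with the Glauber dynamics. The proofs combine an entropy inequality, the OSSS inequality and multilevel Monte Carlo.
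\end{abstract}

\section{Introduction}

A two-state \emph{spin system} on an $n$-vertex graph $G=(V,E)$ is specified by a potential $f:\{0,1\}^V\to\R$. In a uniform \emph{external field} $h\in\R$, its \emph{Gibbs distribution} is
\begin{equation}\label{eq:gibbs}
\mu_h(x)=\exp\big(f(x)+h|x|\big)/Z_h,\qquad |x|=\sum_{v\in V}x_v .
\end{equation}
The system is \emph{monotone} if $f$ is supermodular, so that raising one spin never discourages raising another. We work with monotone systems of bounded degree and bounded interaction strength that are \emph{local} in the sense of Section~\ref{sec:local}. Every Markov random field on $G$ is local. Examples include the ferromagnetic Ising model with fields of mixed sign, the hard-core model on a bipartite graph (after summing out one side), and the random-cluster representation of the ferromagnetic Potts model in a positive field.

The standard route to sampling from \eqref{eq:gibbs} is through decay of correlations. Blanca, Caputo, Sinclair and Vigoda~\cite{BCSV} showed that on cubes of $\Z^d$, \emph{strong spatial mixing} (SSM) gives optimal relaxation times for block dynamics and for the Swendsen-Wang dynamics, and nearly optimal mixing of systematic scan for monotone systems. On general graphs, spectral and entropic independence play a similar role~\cite{ALO,CLV,FY}. These hypotheses quantify over \emph{all} boundary conditions or pinnings. They can therefore be destroyed by a metastable phase, even one that has negligible weight under $\mu_h$.

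Much less is known beyond this regime. The bipartite hard-core model above the uniqueness threshold and the ferromagnetic Potts model are \#BIS-hard~\cite{Cai,GJ}, and the recent general algorithm of Liu and Yin~\cite{LY} takes time $\exp(O(n^{1/3}\log^{4/3}n))$. Polynomial-time algorithms have relied on an explicit description of the phases or on special geometry. They cover, for example, lattices at very low temperature or with many colors~\cite{HPR,BCHPT}, expanders~\cite{JKP,NP} and random regular graphs~\cite{GS}.

Our first result is that for symmetric systems none of this is needed, except at a small set of fields. A \emph{symmetry} is an automorphism of $G$ that preserves $f$. We say that an algorithm \emph{samples} $\mu_h$ if, for every input accuracy $\eps\in(0,1/2)$, its output is within total variation distance $\eps$ of $\mu_h$. All constants may depend on the degree bound, the interaction strength and the locality constant of the system.

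\begin{theorem}\label{thm:symmetric}
For all $\kappa\ge1$ and $\theta>0$ there are a constant $C$ and an algorithm with running time $(n/\eps)^C$ such that the following holds. For every local monotone system whose symmetries have at most $\kappa$ orbits on $V$, the algorithm samples $\mu_h$ for all $h\in[-1,1]$ outside a set of Lebesgue measure at most $\theta$.
\end{theorem}

\noindent
Other ranges of $h$ are covered by absorbing part of the field into $f$. The algorithm only evaluates $f$. It is not told the symmetries, the number of phases, or which phase dominates.

Two classical models illustrate the theorem. The \emph{hard-core model} on a bipartite graph with sides $L$ and $R$ gives an independent set $I$ weight $\lambda_L^{|I\cap L|}\lambda_R^{|I\cap R|}$. The \emph{ferromagnetic $q$-state Potts model} with field $B$ gives a coloring a factor $e^\beta$ for each monochromatic edge and a factor $e^B$ for each vertex of color $1$.

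\begin{cor}\label{cor:models}
Fix integers $d,q\ge2$, a compact set $\mathcal P\subset(0,\infty)^2$ and $\theta>0$. There are polynomial-time algorithms with the following guarantees on every connected vertex-transitive graph of degree at most $d$.
\begin{enumerate}
\item[(i)] If the graph is bipartite, the hard-core model is sampled for all $(\lambda_L,\lambda_R)\in\mathcal P$ outside a set of measure at most $\theta$.
\item[(ii)] The $q$-state Potts model is sampled for all $(\beta,B)\in\mathcal P$ outside a set of measure at most $\theta$.
\end{enumerate}
\end{cor}

\noindent
The closest earlier result on general vertex-transitive graphs is due to Narang~\cite{Narang}. He samples and counts in the hard-core model at large fugacity $\lambda_L=\lambda_R$, in time exponential in the threshold rank of the graph; this rank can be linear in $n$. Corollary~\ref{cor:models} treats tori, expanders and all other Cayley graphs of bounded degree by one method, and it includes intermediate temperatures.

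Theorem~\ref{thm:symmetric} comes from a criterion that needs no symmetry. We say that \emph{pair correlation decay} (PCD) holds on an interval $I$, with rate function $\varphi(r)\to0$, if
\begin{equation}\label{eq:pcd}
\sum_{w:\,\dist(u,w)>r}\Cov_{\mu_s}(x_u,x_w)\le\varphi(r)\qquad\text{for all }s\in I,\ u\in V,\ r\ge0 .
\end{equation}
Only the unconditioned distribution appears in \eqref{eq:pcd}, and $\varphi$ may tend to zero arbitrarily slowly.

\begin{theorem}\label{thm:pcd}
For every $\delta_0\in(0,1]$ and every rate function $\varphi$, there is a polynomial-time algorithm that samples $\mu_0$ for every local monotone system with PCD on $[-\delta_0,\delta_0]$.
\end{theorem}

\noindent
Thus a phase transition obstructs sampling only if it occurs at the field of interest. The theorem allows first-order transitions on both sides of the interval, where annealing in the field can get stuck. When PCD holds on a larger interval, standard Markov chains are enough.

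\begin{theorem}\label{thm:block}
For every $\delta_0\in(0,1]$ and every rate function $\varphi$ there is a constant $C$ such that the following holds for local monotone systems of interaction strength $A$. If PCD holds on $[-2A-\delta_0,\delta_0]$, then every heat-bath block dynamics with $\ell$ blocks, started from the all-$0$ configuration, is within distance $\eps$ of $\mu_0$ after $\ell(n/\eps)^C$ steps. If PCD holds on $[-2A-\delta_0,2A+\delta_0]$, the same is true from every initial configuration.
\end{theorem}

These results do not settle the complexity of \#BIS. They concern sampling, and we do not obtain an approximation scheme for $Z_h$, since we do not know that our hypotheses survive pinning. The exceptional sets depend on the graph and may contain the lines $\lambda_L=\lambda_R$; the zero-field Potts model is also not covered. The exponents are large, and in Theorem~\ref{thm:symmetric} our bound on $C$ is of tower type in $1/\theta$.

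Section~\ref{sec:background} contains definitions and standard facts. Section~\ref{sec:disagreements} shows that PCD confines the effect of changing one spin, and Section~\ref{sec:block} deduces Theorem~\ref{thm:block}. In Section~\ref{sec:sampler} we construct the non-local chain and prove Theorem~\ref{thm:pcd}. Theorem~\ref{thm:symmetric} and Corollary~\ref{cor:models} are proved in Section~\ref{sec:symmetric}.

\subsection{Overview of Techniques}

We first change one spin and explore the resulting disagreements, as in disagreement percolation~\cite{vdBM}. Suppose that a long exploration is not exponentially unlikely. Then conditioning on it costs little entropy. An entropy inequality shows that the explored sites must then be disagreements between two \emph{unconditioned} samples, taken at slightly smaller and larger fields. On the other hand, the OSSS inequality~\cite{OSSS,DRT,Hut} and PCD show that no adaptive search can find such disagreements at a high rate. Hence the size of the exploration has an exponential tail. The entropy inequality uses the supermodularity behind the transport proofs of the four functions theorem~\cite{GRST,HKS} and the variational principle of Liu and Yin~\cite{LY}, here with an adaptive order.

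The exponential tail gives a weak Poincar\'e inequality for monotone functions. Deriving such inequalities from disagreements goes back to~\cite{CRV}, and they are used for sampling in~\cite{HMRW,GS}. Combined with monotone comparison in the spirit of~\cite{PW}, the inequality shows that block dynamics converges quickly from any start that lies between a sample of $\mu_{h-\delta}$ and a sample of $\mu_{h+\delta}$.

It remains to produce such a start. We use a discrete form of F\"ollmer's process, or stochastic localization~\cite{Fol,Eldan,EMS}. Its drift is normally as hard to compute as the distribution itself. We modify the process by adding, after each step, a small random shift \emph{common to all sites}. For a monotone system, smoothing in this single direction makes the drift Lipschitz in every direction. Only $O(\log n)$ steps are then needed, and a multilevel fixed-point scheme of the kind introduced in~\cite{EHJK,BJKK} evaluates the drifts at a constant factor of overhead per step.

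Finally, the total covariance of a spin is the derivative of its mean, so it integrates to one over all fields. With boundedly many orbits, this yields an averaged form of PCD at most fields.

\section{Background}\label{sec:background}

\subsection{Monotone spin systems}

Throughout, $n\ge2$ and $G$ has maximum degree at most $\Delta\ge2$. We call its vertices \emph{sites} and identify a configuration with the set of sites where it equals $1$. A ball of radius $r$ contains at most $\Delta^{r+1}$ sites. ``Increasing'' always means non-decreasing, and $\ind$ denotes an indicator.

For a function $F$ on $\{0,1\}^V$, let $\partial_vF(x)=F(x\cup\{v\})-F(x\setminus\{v\})$. The system is \emph{monotone} if every $\partial_vf$ is increasing. Equivalently, $f(x\wedge y)+f(x\vee y)\ge f(x)+f(y)$ for all $x,y$. It has \emph{interaction strength} $A\ge1$ if $|\partial_vf|\le A$ for all $v$. We set
\[
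H=2A+5,\qquad \alpha=1/(1+e^{A+H}).
\]
We write $\E_s$ and $\Cov_s$ for expectation and covariance under $\mu_s$, and define
\[
m_u(s)=\E_s[x_u],\qquad \chi_{r,r'}(u,s)=\sum_{w:\,r<\dist(u,w)\le r'}\Cov_s(x_u,x_w),
\]
where $r'=\infty$ is allowed. The following facts are standard; see~\cite[Chapter 2]{Grimmett}.

\begin{fact}\label{fact:fkg}
Let $W\subseteq V$ and let $F,F'$ be increasing functions.
\begin{enumerate}
\item[(i)] For $v\notin W$, the probability $\mu_s(x_v=1\mid x_W=\eta)$ is increasing in $\eta$ and in $s$. It lies in $[\alpha,1-\alpha]$ when $|s|\le H$.
\item[(ii)] $0\le\E_s[\Cov_s(F,F'\mid x_W)]\le\Cov_s(F,F')$.
\item[(iii)] $m_u'(s)=\sum_w\Cov_s(x_u,x_w)$.
\end{enumerate}
\end{fact}

\noindent
The upper bound in (ii) is the law of total covariance together with the FKG inequality for the increasing functions $\E_s[F\mid x_W]$ and $\E_s[F'\mid x_W]$.

Running times count evaluations of $f$, operations on real numbers (including elementary functions), and draws of uniform and Gaussian variables.

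\subsection{Sequential couplings}\label{sec:sequential}

Let $U_1,\dots,U_n$ be independent uniform variables in $(0,1)$, and let $\cF_t=\sigma(U_1,\dots,U_t)$. Let $v_1,\dots,v_n$ be an ordering of $V$ and let $p_1,\dots,p_n\in[0,1]$. We assume that both are \emph{predictable}, that is, $v_t$ and $p_t$ are $\cF_{t-1}$-measurable. The \emph{thresholds} $p=(p_t)$ generate a configuration $X$ by the rule $X_{v_t}=\ind(U_t\le p_t)$.

We say that $X$ is \emph{driven by} $\mu_s$ if
\[
p_t=\mu_s(x_{v_t}=1\mid X_{v_1},\dots,X_{v_{t-1}}).
\]
In this case the conditional distributions given the revealed spins form a martingale. Hence, for any stopping time $T$, the law of $X$ given $\cF_T$ is $\mu_s(\cdot\mid X_{v_1},\dots,X_{v_T})$. This remains true for $T\ge1$ if the first spin is prescribed. It also remains true in a larger filtration, as long as the order is predictable and each input is uniform given the past. By Fact~\ref{fact:fkg}(i), configurations driven by ordered fields, with the same order and the same inputs, stay ordered.

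\subsection{Local systems}\label{sec:local}

We now reveal a \emph{pair} of spins at each site, and call a site a \emph{disagreement} if its two spins differ. A \emph{search rule} looks at the pairs revealed so far, and either stops or names an unrevealed site adjacent to a revealed one.

Given a search rule, a site $v$ and fields $a\le b$, the \emph{$(a,b)$-exploration from $v$} is the following sequential coupling. Set $v_1=v$ and $(X^-_v,X^+_v)=(0,1)$. Reveal further sites according to the rule, with $X^-$ driven by $\mu_a$ and $X^+$ driven by $\mu_b$. Let $\tau$ be the number of sites revealed when the rule stops. The remaining sites are then revealed in a fixed order.

\begin{dfn}\label{def:local}
A monotone system is \emph{local}, with constant $c\in(0,1]$, if there is a search rule such that for all $v$ and all $-H\le a\le b\le H$:
\begin{enumerate}
\item[(L1)] If $W=\{v_1,\dots,v_\tau\}$ and $\eta,\eta'$ both lie between $X^-_W$ and $X^+_W$, then $f(\eta,y)-f(\eta',y)$ does not depend on $y\in\{0,1\}^{V\setminus W}$.
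\item[(L2)] For every $k\ge1$, the probability that $\tau\ge k$ and that fewer than $ck$ of $v_1,\dots,v_k$ are disagreements is at most $c^{-1}e^{-ck}$.
\end{enumerate}
\end{dfn}

\noindent
A \emph{Markov random field}, in which $\partial_vf$ depends only on the neighbors of $v$, is local with $c=1/(\Delta+1)$. The rule reveals neighbors of disagreements until none is left. Then (L1) is the Markov property, and the event in (L2) is empty. The Potts model is treated in Section~\ref{sec:models}.

For $s\in[a,b]$ and $i\in\{0,1\}$, let $X^{i,s}$ have spin $i$ at $v$ and be driven by $\mu_s$ afterwards, using the order and inputs of the exploration. Then $X^{i,s}$ has law $\mu_s(\cdot\mid x_v=i)$, it is increasing in $s$, and
\begin{equation}\label{eq:between}
X^-\le X^{0,s}\le X^{1,s}\le X^+,\qquad X^{1,s}\setminus X^{0,s}\subseteq\{v_1,\dots,v_\tau\}.
\end{equation}
The inclusion holds because, by (L1), the two configurations have the same thresholds after time $\tau$.

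From now on, constants may depend on $\Delta$, $A$ and $c$. We put $C_0=\alpha^{-1}+c^{-1}$.

\subsection{Block dynamics}

Let $\Lambda_1,\dots,\Lambda_\ell$ be sets that cover $V$. The \emph{heat-bath block dynamics} $P_s$ chooses one of them uniformly and resamples it from $\mu_s$, given the other spins. Single-site blocks give the \emph{Glauber dynamics}.

The operator $P_s$ is an average of conditional expectations, so it is self-adjoint and positive semidefinite in $L_2(\mu_s)$. Resampling the chosen block by a sequential coupling gives a \emph{monotone coupling}: copies with ordered initial states and ordered fields stay ordered. In particular, $P_s$ maps increasing functions to increasing functions. Every site $u$ lies in a block, and the expected conditional variance grows with the block. Therefore the Dirichlet form satisfies
\begin{equation}\label{eq:dirichlet}
\mathcal E_s(F,F)=\E_s[F\,(F-P_sF)]\ge\frac{\alpha}{2\ell}\,\E_s[(\partial_uF)^2]\qquad\text{for all }u\in V,\ |s|\le H .
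\end{equation}

\section{PCD and the spread of disagreements}\label{sec:disagreements}

In this section we show that PCD forces the exploration to stop quickly. It suffices to assume the following averaged version, which is the one we can verify for symmetric systems.

\begin{dfn}\label{def:regular}
Let $\delta\in(0,1]$ and suppose that $[h-3\delta,h+3\delta]\subseteq[-H,H]$. The field $h$ is \emph{$\delta$-regular} if there is an integer $r\ge0$ such that, for all $u\in V$,
\begin{align}
m_u(h+3\delta)-m_u(h-3\delta)&\le\frac{c}{6\Delta^{r+1}},\label{eq:R1}\\
\int_{h-3\delta}^{h+3\delta}\chi_{r,\infty}(u,s)\,ds&\le\frac{c\delta}{6}.\label{eq:R2}
\end{align}
\end{dfn}

\begin{fact}\label{fact:regular}
Given $\delta_0\in(0,1]$ and $\varphi$, there is $\delta>0$ such that $h$ is $\delta$-regular whenever PCD holds on $[h-\delta_0,h+\delta_0]\subseteq[-H,H]$.
\end{fact}

\begin{dfn}
The distribution $\mu_s$ is \emph{$\gamma$-stable} if for each site $v$ there is a coupling $X^0\le X^1$ of $\mu_s(\cdot\mid x_v=0)$ and $\mu_s(\cdot\mid x_v=1)$ with the following property. For each $k\ge1$, with probability at least $1-C_0e^{-\gamma k}$, the set $X^1\setminus X^0$ lies in a connected set of fewer than $k$ sites that contains $v$.
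\end{dfn}

\begin{theorem}\label{thm:stable}
If $h$ is $\delta$-regular, then $\mu_s$ is $(c\delta/4)$-stable for all $s\in[h-\delta,h+\delta]$.
\end{theorem}

\noindent
By \eqref{eq:between}, the theorem follows from the next lemma. At scale $k$ the lemma uses only covariances up to distance $2k$, which will matter in Section~\ref{sec:symmetric}.

\begin{lemma}\label{lem:tail}
Let $k\ge1$, and let $h$ and $\delta$ satisfy the conditions of Definition~\ref{def:regular} with $\chi_{r,2k}$ in place of $\chi_{r,\infty}$. Then the $(h-\delta,h+\delta)$-exploration from any site satisfies
\[
\Pr[\tau\ge k]\le C_0e^{-c\delta k/4}.
\]
\end{lemma}

The proof plays two inequalities against each other. For thresholds $p$ that generate $X$, define
\[
\cost_s(p)=\E\sum_{t=1}^n\KL\big(p_t\,\big\|\,\mu_s(x_{v_t}=1\mid X_{v_1},\dots,X_{v_{t-1}})\big),
\]
where $\KL$ denotes relative entropy, here between Bernoulli laws. The first inequality says that a configuration of low cost is almost dominated by a sample at a larger field.

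\begin{lemma}\label{lem:entropy}
Let $X$ be generated by thresholds $p$, let $\delta>0$, and let $Y^\pm$ be driven by $\mu_{s\pm\delta}$ with the same order and inputs. Then
\[
\delta\,\E|X\setminus Y^+|\le\cost_s(p)\qquad\text{and}\qquad\delta\,\E|Y^-\setminus X|\le\cost_s(p).
\]
\end{lemma}

\noindent
The second is a form of the two-function OSSS inequality for monotonic measures~\cite{DRT,Hut}. We include the short proof in the form we need.

\begin{lemma}\label{lem:osss}
Let $Y$ be driven by $\mu_s$, let $T\le n$ be a stopping time, and let $\mathcal A\in\cF_T$. Then, for every site $w$,
\[
\big|\E[\ind_{\mathcal A}\,(Y_w-m_w(s))]\big|\le2\sum_{u}\Pr[u\in\{v_1,\dots,v_T\}]\;\Cov_s(x_u,x_w).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Put $a=h-\delta$ and $b=h+\delta$, and explore from $v$. Let $\mathcal B$ be the event that $\tau\ge k$ and that at least $ck$ of the first $k$ sites are disagreements. By (L2), it suffices to show that $\Pr[\mathcal B]\le\alpha^{-1}e^{-c\delta k/4}$. We may assume that $\Pr[\mathcal B]>0$, and we set $K=\log(1/(\alpha\Pr[\mathcal B]))$.

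We first realize the exploration conditioned on $\mathcal B$ as a sequential coupling. The pair $\omega_t=(X^-_{v_t},X^+_{v_t})$ takes values in $\{00,01,11\}$, and $v_t$ is a function of $\omega_{<t}=(\omega_1,\dots,\omega_{t-1})$. On fresh uniform inputs, use the thresholds
\[
p^-_t=\Pr[\omega_t=11\mid\omega_{<t},\mathcal B],\qquad p^+_t=\Pr[\omega_t\ne00\mid\omega_{<t},\mathcal B].
\]
They generate the conditioned process, which we again call $(X^-,X^+)$. We work with this realization for the rest of the proof.

The conditioned law of $(\omega_t)$ has relative entropy $K-\log(1/\alpha)$ with respect to the original law. Apply the chain rule, and at each step $t\ge2$ keep only one coordinate of $\omega_t$, which can only decrease relative entropy. The prescribed first spin costs at most $\log(1/\alpha)$. Hence
\[
\cost_a(p^-)\le K,\qquad\cost_b(p^+)\le K .
\]

Fix $s\in[\delta,2\delta]$. Let $Y^-\le Y^+$ be driven by $\mu_{a-s}$ and $\mu_{b+s}$, with the same order and inputs and with no prescribed spin. Let $W=\{v_1,\dots,v_k\}$. A site of $X^+\setminus X^-$ belongs to $Y^+\setminus Y^-$ unless it lies in $X^+\setminus Y^+$ or in $Y^-\setminus X^-$. So Lemma~\ref{lem:entropy} gives
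\begin{equation}\label{eq:lower}
\E\sum_{w\in W}(Y^+_w-Y^-_w)\ge ck-\frac{2K}{\delta}.
\end{equation}

We next bound the same sum from above. All of $W$ lies within distance $k$ of $v$. For each site $w$ within distance $k$ of $v$, stop just before the exploration comes close to $w$:
\[
T_w=\min\{t\ge0:\ t=k\ \text{ or }\ \dist(v_{t+1},w)\le r\},\qquad\mathcal A_w=\{T_w<k\}.
\]
Since the order is predictable, $T_w$ is a stopping time. If $w\in W$, then $\mathcal A_w$ occurs. The sites $v_1,\dots,v_{T_w}$ belong to $W$ and are at distance in $(r,2k]$ from $w$. Applying Lemma~\ref{lem:osss} to $Y^+$ and to $Y^-$, and using \eqref{eq:R1}, we get
\[
\E[\ind_{\mathcal A_w}(Y^+_w-Y^-_w)]\le\frac{c\Pr[\mathcal A_w]}{6\Delta^{r+1}}+2\sum_{u:\,r<\dist(u,w)\le2k}\Pr[u\in W]\,\big(\Cov_{b+s}+\Cov_{a-s}\big)(x_u,x_w).
\]
At most $k\Delta^{r+1}$ of the events $\mathcal A_w$ occur. Summing over $w$,
\[
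\E\sum_{w\in W}(Y^+_w-Y^-_w)\le\frac{ck}{6}+2\sum_u\Pr[u\in W]\,\big(\chi_{r,2k}(u,b+s)+\chi_{r,2k}(u,a-s)\big).
\]
The law of $W$ does not depend on $s$, and $\sum_u\Pr[u\in W]=k$. By hypothesis, the average of the right-hand side over $s\in[\delta,2\delta]$ is thus at most $ck/6+2ck/6=ck/2$. Comparing with \eqref{eq:lower} gives $K\ge c\delta k/4$, as required.
\end{proof}

It remains to prove the two lemmas and Fact~\ref{fact:regular}.

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $\mathrm{ent}$ be the binary entropy function. For thresholds $p$ that generate $X$, put
\[
J_s(p)=\E\Big[f(X)+s|X|+\sum_t\mathrm{ent}(p_t)\Big].
\]
Expand $-\log\mu_s(X)$ by the chain rule along $v_1,\dots,v_n$. Given $\cF_{t-1}$, the $t$-th term has mean $\mathrm{ent}(p_t)$ plus the $t$-th relative entropy in the definition of the cost. Therefore
\begin{equation}\label{eq:variational}
\log Z_s-J_s(p)=\cost_s(p)\ge0 .
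\end{equation}

Let $p'$ be the thresholds of $Y^+$, so that $J_{s+\delta}(p')=\log Z_{s+\delta}$. The predictable thresholds $p\wedge p'$ and $p\vee p'$ generate $X\wedge Y^+$ and $X\vee Y^+$. Their entropies have the same sum as those of $p$ and $p'$. Since $f$ is supermodular,
\[
J_s(p\wedge p')+J_{s+\delta}(p\vee p')\ge J_s(p)+J_{s+\delta}(p')+\delta\,\E|X\setminus Y^+|.
\]
By \eqref{eq:variational}, the left-hand side is at most $\log Z_s+\log Z_{s+\delta}$, and the first inequality follows. For the second, let $p'$ be the thresholds of $Y^-$ and use
\[
J_{s-\delta}(p\wedge p')+J_s(p\vee p')\ge J_s(p)+J_{s-\delta}(p')+\delta\,\E|Y^-\setminus X|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:osss}]
Let $U'$ be an independent copy of $U$. The order and the time $T$ remain functions of $U$. For $0\le t\le n$, let $Y^t$ be driven by $\mu_s$, with input $U_i$ when $t<i\le T$ and input $U'_i$ otherwise. The event $\{i\le T\}$ belongs to $\cF_{i-1}$, so each input is uniform given the joint past of $U$ and $U'$.

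Given $\cF_T$, the configurations $Y^0$ and $Y$ have the same law. Given all of $U$, the configuration $Y^n$ has law $\mu_s$. Also $Y^t=Y^{t-1}$ when $t>T$. Hence the quantity to be bounded is
\[
\big|\E[\ind_{\mathcal A}(Y^0_w-Y^n_w)]\big|\le\sum_{t=1}^n\E\big[\ind(t\le T)\,|Y^t_w-Y^{t-1}_w|\big].
\]

Condition on $(U_i,U'_i)_{i<t}$ and suppose that $t\le T$. The configurations $Y^t$ and $Y^{t-1}$ share the spins $\eta$ on $v_1,\dots,v_{t-1}$. Their spins at $v_t$ are independent, each with mean $p=\mu_s(x_{v_t}=1\mid\eta)$. They use the same inputs afterwards, so they are ordered as their spins at $v_t$ are. The conditional mean of $|Y^t_w-Y^{t-1}_w|$ is therefore
\[
2p(1-p)\big(\E_s[x_w\mid\eta,x_{v_t}=1]-\E_s[x_w\mid\eta,x_{v_t}=0]\big)=2\,\Cov_s(x_{v_t},x_w\mid\eta).
\]
Given only $\cF_{t-1}$, the sites $v_1,\dots,v_t$ are fixed and $\eta$ is distributed according to $\mu_s$. By Fact~\ref{fact:fkg}(ii), averaging over $\eta$ gives at most $2\,\Cov_s(x_{v_t},x_w)$. Now sum over $t$.
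\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:regular}]
Choose $r$ with $\varphi(r)\le c/36$. Then \eqref{eq:R2} holds for every $\delta\le\delta_0/3$. By Fact~\ref{fact:fkg}(iii) we have $m_u'\le1+\varphi(0)$ on the interval, so \eqref{eq:R1} holds once $\delta$ is small enough.
\end{proof}

\section{PCD and block dynamics}\label{sec:block}

We now turn stability into a bound on the rate of convergence. Say that a random configuration $X$ is \emph{$(a,b)$-sandwiched with error $\eps$} if it can be coupled with $X^-\sim\mu_a$ and $X^+\sim\mu_b$ so that $X^-\le X\le X^+$ with probability at least $1-\eps$.

\begin{lemma}\label{lem:converge}
For each $\gamma>0$ there is a constant $C$ such that the following holds. Let $-H\le a\le h\le b\le H$, and suppose that $\mu_s$ is $\gamma$-stable for all $s\in[a,b]$. If the initial state is $(a,b)$-sandwiched with error $\eps/(4n)$, then after $\ell(n/\eps)^C$ steps the block dynamics $P_h$ is within distance $\eps$ of $\mu_h$.
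\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
By Fact~\ref{fact:regular} and Theorem~\ref{thm:stable}, there is $\gamma>0$ such that $\mu_s$ is $\gamma$-stable on $[-2A,0]$ under the first hypothesis, and on $[-2A,2A]$ under the second.

After $\ell\lceil\log(4n^2/\eps)\rceil$ steps of $P_0$, every site has been resampled, except with probability $\eps/(4n)$. Each threshold used lies between $1/(1+e^{A})$ and $1/(1+e^{-A})$. Given the choices of blocks, the inputs used in the last updates of distinct sites are independent. So the current state lies between two product measures with these parameters. Comparing conditional probabilities shows that the first product measure dominates $\mu_{-2A}$ and that the second is dominated by $\mu_{2A}$. The state is therefore $(-2A,2A)$-sandwiched with error $\eps/(4n)$.

If the chain starts from the all-$0$ configuration, it also stays below a stationary copy, and so it is $(-2A,0)$-sandwiched. In both cases Lemma~\ref{lem:converge} applies.
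\end{proof}

Lemma~\ref{lem:converge} rests on a weak Poincar\'e inequality for increasing functions. The restriction to increasing functions is what allows us to avoid pinned distributions.

\begin{lemma}\label{lem:poincare}
Let $|s|\le H$ and let $\mu_s$ be $\gamma$-stable. For every increasing $F:\{0,1\}^V\to[0,1]$ and every $k\ge1$,
\[
\E_s\big|F-\E_sF\big|\le n\,(2\Delta^2/\alpha)^k\sum_u\E_s[\partial_uF]+nC_0e^{-\gamma k}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:converge}]
Let $s\in[a,b]$, and let $F$ be increasing with values in $[0,1]$. Then $P_s^tF$ has the same two properties. The spectrum of $P_s$ lies in $[0,1]$, so
\[
\mathcal E_s(P_s^tF,P_s^tF)\le\max_{0\le\lambda\le1}(1-\lambda)\lambda^{2t}\le\frac1{2t}.
\]
By \eqref{eq:dirichlet}, $\E_s[\partial_uP_s^tF]\le\sqrt{\ell/(\alpha t)}$ for each $u$. Given $\rho\in(0,1/2)$, apply Lemma~\ref{lem:poincare} to $P_s^tF$ with $k=\lceil\gamma^{-1}\log(2nC_0/\rho)\rceil$. This gives a constant $C'$ such that
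\begin{equation}\label{eq:relax}
\E_s\big|P_s^tF-\E_sF\big|\le\rho\qquad\text{for }t=\lceil\ell(n/\rho)^{C'}\rceil .
\end{equation}
Replacing $F$ by $1-F$ gives the same bound for decreasing functions. If $|s'-s|\le1/n$, then the density $\mu_{s'}/\mu_s$ is monotone and at most $e$. By reversibility and \eqref{eq:relax},
\begin{equation}\label{eq:anneal}
\|\mu_{s'}P_s^t-\mu_s\|_{\mathrm{TV}}\le2\rho .
\end{equation}

Put $L=\lceil2Hn\rceil$ and $T=Lt$. Start from $\mu_a$ and raise the field to $h$ in $L$ equal increments, running $t$ steps after each increment. By \eqref{eq:anneal}, the resulting law is within $2L\rho$ of $\mu_h$. By the monotone coupling, it is dominated by $\mu_aP_h^T$. The same argument works downwards from $\mu_b$.

Now run three copies $X^-_j,X_j,X^+_j$ of $P_h$ under the monotone coupling, started from the sandwich. We have just shown that
\[
\E|X^-_T|\ge\E_h|x|-2L\rho n,\qquad\E|X^+_T|\le\E_h|x|+2L\rho n .
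\]
The law of $X^-_T$ is dominated by $\mu_h$, so the first inequality puts it within distance $2L\rho n$ of $\mu_h$. On the event $\mathcal G$ that the initial states are ordered, $X_T\ne X^-_T$ implies $|X^+_T|-|X^-_T|\ge1$. Hence
\[
\Pr[X_T\ne X^-_T]\le\Pr[\mathcal G^c]+\E\big[\ind_{\mathcal G}(|X^+_T|-|X^-_T|)\big]\le(n+1)\Pr[\mathcal G^c]+4L\rho n .
\]
The total error is at most $\eps/2+6L\rho n$. Take $\rho=\eps/(12Ln)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poincare}]
Reveal the spins in a fixed order and consider the Doob martingale of $F$. If $W$ is the set of sites before $v$, the increment at $v$ has mean absolute value $2\,\E_s[\Cov_s(F,x_v\mid x_W)]$. By Fact~\ref{fact:fkg}(ii),
\[
\E_s|F-\E_sF|\le2\sum_v\Cov_s(F,x_v).
\]
Fix $v$, and let $X^0\le X^1$ be the coupling given by stability. Then
\[
2\,\Cov_s(F,x_v)=2\,\Var_s(x_v)\,\E[F(X^1)-F(X^0)]\le\E[F(X^1)-F(X^0)].
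\]

At most $\Delta^{2j}$ connected sets of size $j$ contain $v$. So the family $\mathcal D$ of subsets of such sets with $j<k$ has at most $(2\Delta^2)^k$ members. The event $X^1\setminus X^0\notin\mathcal D$ contributes at most $C_0e^{-\gamma k}$ to the last expectation.

Let $D=\{u_1,\dots,u_j\}\in\mathcal D$. Since $\Pr[X^0=x]\le\mu_s(x)/\alpha$, the event $X^1\setminus X^0=D$ contributes at most
\[
\frac1\alpha\sum_{i=1}^j\ \sum_{x:\,x\cap D=\emptyset}\mu_s(x)\,\partial_{u_i}F\big(x\cup\{u_1,\dots,u_{i-1}\}\big)\le\alpha^{-k}\sum_u\E_s[\partial_uF].
\]
Here we used that changing one spin changes $\mu_s(x)$ by a factor of at most $1/\alpha$. Summing over $D$ and $v$ completes the proof.
\end{proof}

\section{PCD and non-local sampling}\label{sec:sampler}

To apply Lemma~\ref{lem:converge} on a short interval we need a sandwiched initial state. The next lemma provides one. It uses neither locality nor any decay of correlations.

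\begin{lemma}\label{lem:sandwich}
For all $A\ge1$ and $\delta>0$ there are a constant $C$ and an algorithm that, for every monotone system of interaction strength $A$, produces in time $(n/\eps)^C$ a configuration that is $(-\delta,\delta)$-sandwiched with error $\eps$.
\end{lemma}

\begin{theorem}\label{thm:sampler}
For each $\delta\in(0,1]$ there is a polynomial-time algorithm that samples $\mu_h$ whenever the system is local and $h$ is $\delta'$-regular for some $\delta'\ge\delta$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:stable}, $\mu_s$ is $(c\delta/4)$-stable for $|s-h|\le\delta$. Apply Lemma~\ref{lem:sandwich} with error $\eps/(4n)$ to the potential $f(x)+h|x|$, whose strength is at most $A+H$. Then run the Glauber dynamics and use Lemma~\ref{lem:converge}.
\end{proof}

\noindent
Theorem~\ref{thm:pcd} follows from Theorem~\ref{thm:sampler} and Fact~\ref{fact:regular}. The rest of this section proves Lemma~\ref{lem:sandwich}. We pass to real spins in Section~\ref{sec:real}, define the non-local chain in Section~\ref{sec:chain}, and implement it in Section~\ref{sec:implement}. We write $\one$ for the all-ones vector and $\|\cdot\|$ for the Euclidean norm. On $\R^V$, the symbol $\partial_v$ denotes a partial derivative.

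\subsection{Real spins}\label{sec:real}

Let $\tilde f$ be the multilinear extension of $f$ to $[0,1]^V$. Each $\partial_v\tilde f$ is increasing, is bounded by $A$ in absolute value, and does not depend on coordinate $v$. Fix an increasing $C^2$ piecewise polynomial $\psi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$, and apply it coordinatewise. Define
\[
g(z)=\tilde f(\psi(z))+R\sum_v\sqrt{1+z_v^2},\qquad\pi_s(dz)\propto\exp\Big(g(z)-\tfrac12\|z-s\one\|^2\Big)\,dz .
\]
We always take $R\ge2^{3/2}A\|\psi''\|_\infty$, so that all second partial derivatives of $g$ are nonnegative, including the diagonal ones. Also $|\partial_vg|\le\Gamma:=R+A\|\psi'\|_\infty$.

\begin{lemma}\label{lem:real}
There are $R$ and $s>0$, depending only on $A$ and $\delta$, with the following property. Under $\pi_s$, the configuration $(\ind(z_v>-1))_v$ is stochastically dominated by $\mu_\delta$. Under $\pi_{-s}$, the configuration $(\ind(z_v\ge1))_v$ stochastically dominates $\mu_{-\delta}$.
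\end{lemma}

\begin{proof}
For $s'\in\R$, let $w_-,w_0,w_+$ be the integrals of $\exp(R\sqrt{1+t^2}-(t-s')^2/2)$ over $(-\infty,-1]$, $(-1,1)$ and $[1,\infty)$. At $s'=0$ we have $w_+=w_-$, and $w_0/w_+\to0$ as $R\to\infty$. Choose $R$ large and then $s$ small, so that for $s'=\pm s$,
\[
\frac{w_++e^{2A}w_0}{w_-}\le e^\delta,\qquad\frac{w_+}{w_-+e^Aw_0}\ge e^{-\delta}.
\]

Under $\pi_{s'}$, the conditional density of $z_v$ given the other coordinates is proportional to the integrand above times $e^{a\psi(t)}$, where $a=\partial_v\tilde f(\psi(z))\in[-A,A]$. So the conditional odds of $z_v>-1$ are at most $e^{a+\delta}$, and those of $z_v\ge1$ are at least $e^{a-\delta}$.

Suppose that $\ind(z>-1)\le x$. Then $\psi(z)\le x$, and hence $a\le\partial_vf(x)$. We can therefore couple the Glauber dynamics for $\pi_s$ and for $\mu_\delta$ so that the relation $\ind(z>-1)\le x$ is preserved. Start with $z\sim\pi_s$ and $x=\one$, and let time tend to infinity. This proves the first claim. The second is proved in the same way, preserving $x\le\ind(z\ge1)$ and starting from the all-$0$ configuration.
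\end{proof}

\subsection{The non-local chain}\label{sec:chain}

Fix $R$ and $s$ as in Lemma~\ref{lem:real}. Let $S$ be the number of steps, to be chosen below. Let $\mathcal C$ be the class of $C^2$ functions $\Phi$ on $\R^V$ with $|\partial_v\Phi|\le\Gamma$ whose second partial derivatives are all bounded and nonnegative. It contains $g$ and its translates. With $N$ a standard Gaussian vector, define
\[
\cH\Phi(y)=\log\E\,e^{\Phi(y+N/\sqrt S)},\qquad K_\Phi(y,dz)\propto\exp\Big(\Phi(z)-\tfrac S2\|z-y\|^2\Big)\,dz .
\]

\begin{fact}\label{fact:heat}
Let $\Phi,\Phi'\in\mathcal C$.
\begin{enumerate}
\item[(i)] $\cH\Phi\in\mathcal C$, and $\nabla\cH\Phi(y)$ is the mean of $\nabla\Phi$ under $K_\Phi(y,\cdot)$.
\item[(ii)] If $\nabla\Phi\le\nabla\Phi'$ everywhere, then $K_\Phi(y,\cdot)$ is stochastically dominated by $K_{\Phi'}(y',\cdot)$ for all $y\le y'$, and $\nabla\cH\Phi\le\nabla\cH\Phi'$.
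\end{enumerate}
\end{fact}

Let $\zeta_1,\dots,\zeta_{S+1}$ be independent and uniform in $[-1,1]$, and let $\xi$ be a bounded function of them. We think of $\xi$ as a random shift that is disclosed gradually. Define random functions in $\mathcal C$ by
\[
\Psi_S(y)=\E[g(y+\xi\one)\mid\zeta_1,\dots,\zeta_S],\qquad
\bar\Psi_j=\E[\Psi_j\mid\zeta_1,\dots,\zeta_{j-1}],\qquad\Psi_{j-1}=\cH\bar\Psi_j ,
\]
for $j=S,\dots,1$. Let $Q^\xi$ be the law of the following process. Set $y_0=0$. For $j=1,\dots,S$:
\begin{enumerate}
\item draw $y_j$ from $K_{\bar\Psi_j}(y_{j-1},\cdot)$;
\item draw $\zeta_j$ independently of the past.
\end{enumerate}
Finally, draw $\zeta_{S+1}$ independently of the past. The chain that we run corresponds to
\[
\xi^*=\sigma(\zeta_1+\dots+\zeta_{S+1}),\qquad\sigma=9\Gamma/S .
\]

\begin{lemma}\label{lem:chain}
There is $S=O(\log(n/\eps))$ such that, under $Q^{\xi^*}$, the point $y_S$ can be coupled with $z^\pm\sim\pi_{\pm s}$ so that $z^-\le y_S\le z^+$ with probability at least $1-\eps/2$.
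\end{lemma}

\begin{lemma}\label{lem:implement}
In time $(2^Sn/\eps)^{O(1)}$ one can generate a point $\hat y$, coupled with $y_S$ under $Q^{\xi^*}$, such that $\|\hat y-y_S\|<1$ with probability at least $1-\eps/2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sandwich}]
Output $X=\ind(\hat y>0)$. By Lemmas~\ref{lem:chain} and~\ref{lem:implement}, with probability at least $1-\eps$ we have $\ind(z^-\ge1)\le X\le\ind(z^+>-1)$. Now apply Lemma~\ref{lem:real}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Let $Q_0$ be the law under which the $\zeta_j$ and the increments $y_j-y_{j-1}$ are all independent, and each increment is distributed as $N/\sqrt S$. Then
\begin{equation}\label{eq:density}
\log\frac{dQ^\xi}{dQ_0}=\sum_{j=1}^S\big(\bar\Psi_j(y_j)-\Psi_{j-1}(y_{j-1})\big).
\end{equation}
If $\xi$ is the constant $\pm s$, then $\bar\Psi_j=\Psi_j$ and the sum telescopes. In this case $y_S$ has density proportional to $\exp(g(y\pm s\one)-\|y\|^2/2)$, so $y_S\pm s\one$ has law $\pi_{\pm s}$.

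Let $\xi'$ be $\xi^*$ truncated to $[-s,s]$. Since $\nabla g$ is increasing, $\nabla g(y+\xi'\one)$ lies between $\nabla g(y-s\one)$ and $\nabla g(y+s\one)$. By Fact~\ref{fact:heat}(ii) and backward induction, the gradients of the functions $\bar\Psi_j$ for the three shifts $-s,\xi',s$ are ordered in the same way. By Fact~\ref{fact:heat}(ii) and forward induction, the three processes can be coupled so that they stay ordered. Thus the desired coupling exists for $Q^{\xi'}$, with probability one.

It remains to compare $Q^{\xi^*}$ with $Q^{\xi'}$. Under either law, $\zeta_j$ is independent of $y_j$ and of the earlier variables. So, for either choice of $\xi$ and under either law, $\E\bar\Psi_j(y_j)=\E\Psi_j(y_j)$ and $\E\Psi_S(y_S)=\E g(y_S+\xi\one)$. The mean of \eqref{eq:density} therefore telescopes to $\E g(y_S+\xi\one)-\Psi_0(0)$. The constants $\Psi_0(0)$ cancel when we add the two relative entropies, and
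\begin{align*}
\KL(Q^{\xi^*}\|Q^{\xi'})+\KL(Q^{\xi'}\|Q^{\xi^*})
&=\big(\E_{Q^{\xi^*}}-\E_{Q^{\xi'}}\big)\big[g(y_S+\xi^*\one)-g(y_S+\xi'\one)\big]\\
&\le2\Gamma n\,\E|\xi^*-\xi'|\ \le\ 72\,\Gamma^2n\exp\Big(-\frac{s^2S}{324\,\Gamma^2}\Big).
\end{align*}
The last step uses $|\xi^*|\le18\Gamma$ and Hoeffding's inequality. By Pinsker's inequality, the two laws are within distance $\eps/2$ for some $S=O(\log(n/\eps))$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:heat}]
We use the continuous Holley and FKG inequalities~\cite{Preston,KR}. If probability densities $p,p'$ on $\R^V$ satisfy $p(z)p'(z')\le p(z\wedge z')p'(z\vee z')$ for all $z,z'$, then $p'$ stochastically dominates $p$. If this holds with $p'=p$, then increasing functions are positively correlated under $p$.

The condition holds for the two kernels in (ii). Indeed,
\[
\Phi(z)-\Phi(z\wedge z')\le\Phi(z\vee z')-\Phi(z')\le\Phi'(z\vee z')-\Phi'(z'),
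\]
and $y\cdot(z-z\wedge z')\le y'\cdot(z\vee z'-z')$, while the terms quadratic in $z,z'$ cancel.

Differentiating under the expectation gives the formula for $\nabla\cH\Phi$. Differentiating again gives
\[
\partial_u\partial_v\cH\Phi=\E[\partial_u\partial_v\Phi]+\Cov(\partial_u\Phi,\partial_v\Phi),
\]
computed under $K_\Phi(y,\cdot)$. This is bounded, and it is nonnegative by the FKG inequality. That proves (i). The last claim of (ii) follows from the domination, because $\nabla\Phi$ is increasing and at most $\nabla\Phi'$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:implement}}\label{sec:implement}

Let $\cS\Phi(y)=\E\,\Phi(y+\sigma\zeta\one)$, with $\zeta$ uniform in $[-1,1]$. Define deterministic functions $\Phi_S=\cS g$ and $\Phi_{j}=\cH\cS\Phi_{j+1}$. Put $\xi_j=\sigma(\zeta_1+\dots+\zeta_j)$. For the shift $\xi^*$ we then have $\Psi_j(y)=\Phi_j(y+\xi_j\one)$. Consequently $Y_j=y_j+\xi_j\one$ is a Markov chain: to obtain $Y_{j+1}$, draw a point from $K_{\cS\Phi_{j+1}}(Y_j,\cdot)$ and add $\sigma\zeta_{j+1}\one$.

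The purpose of the shifts is the following estimate. For $\Phi\in\mathcal C$, the Hessian of $\cS\Phi$ is symmetric and has nonnegative entries. Its row sums are
\[
\sum_w\partial_w\partial_v\cS\Phi(y)=\frac{\partial_v\Phi(y+\sigma\one)-\partial_v\Phi(y-\sigma\one)}{2\sigma}\le\frac\Gamma\sigma=\frac S9 .
\]
So its operator norm is at most $S/9$. In particular, $b_j=S^{-1}\nabla\cS\Phi_{j+1}$ is $\frac19$-Lipschitz. It is also bounded in norm by $M=\Gamma\sqrt n$.

\subsubsection{A fixed-point representation}

Let $(O_t)_{t\in\R}$ be the stationary Ornstein--Uhlenbeck process in $\R^V$ with $dO_t=-O_t\,dt+\sqrt{2/S}\,dB_t$. For $j<S$, a point $y$ and a continuous path $O$, let $t\mapsto D_j(y,O,t)$ be the bounded continuous solution of
\begin{equation}\label{eq:fixed}
D_j(y,O,t)=\int_0^\infty e^{-u}\,b_j\big(y+O_{t-u}+D_j(y,O,t-u)\big)\,du .
\end{equation}
The right-hand side is a contraction with ratio $1/9$ in the supremum norm. Hence the solution exists and is unique. It has norm at most $M$, is $\frac18$-Lipschitz in $y$, and depends only on the path up to time $t$.

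The process $Z_t=y+O_t+D_j(y,O,t)$ is stationary and satisfies
\[
dZ_t=(y-Z_t+b_j(Z_t))\,dt+\sqrt{2/S}\,dB_t .
\]
This is the Langevin equation for the strongly log-concave law $K_{\cS\Phi_{j+1}}(y,\cdot)$, which is its unique invariant law. So $Z_0$ has this law. With independent paths $O^0,\dots,O^{S-1}$, we may therefore realize the chain as
\begin{equation}\label{eq:forward}
Y_0=0,\qquad Y_{j+1}=Y_j+O^j_0+D_j(Y_j,O^j,0)+\sigma\zeta_{j+1}\one .
\end{equation}

By stationarity and Fact~\ref{fact:heat}(i), $\E D_j(y,O,0)=\E\,b_j(Z_0)=S^{-1}\nabla\Phi_j(y)$. Extend this identity to $j=S$ by defining $D_S(y,O,t)=S^{-1}\nabla\Phi_S(y)$. Since $\Phi_S=\cS g$, this function is also $\frac18$-Lipschitz and bounded by $M$. We now have $b_j(z)=\E D_{j+1}(z+\sigma\zeta\one,O',0)$, where $O'$ is an independent path. For fixed $(y,O,t)$ and $j<S$, equation \eqref{eq:fixed} becomes
\begin{equation}\label{eq:theta}
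D_j(y,O,t)=\E\,\Theta,\qquad\Theta=D_{j+1}\big(y+O_{t-u}+D_j(y,O,t-u)+\sigma\zeta\one,\ O',\ 0\big).
\end{equation}
The expectation is over independent $u$, $\zeta$ and $O'$, with $u$ a standard exponential variable.

\subsubsection{Multilevel evaluation}

We define randomized estimators $\hat D_{j,N}$ of $D_j$ by recursion on an accuracy level $N\ge0$.

Consider first $j=S$. Draw $\zeta$, put $z=y+\sigma\zeta\one$, and draw $x$ with independent Bernoulli$(\psi(z_v))$ coordinates. The vector with coordinates
\[
S^{-1}\Big(\psi'(z_v)\,\partial_vf(x)+Rz_v\big/\sqrt{1+z_v^2}\Big)
\]
has mean $D_S(y,O,t)$ and norm at most $M$. Let $\hat D_{S,N}$ be the average of $4^N$ independent copies of it.

For $j<S$, let $\hat D_{j,0}=0$. Let $\Theta_l$ be the expression $\Theta$ in \eqref{eq:theta} with $D_j$ and $D_{j+1}$ replaced by $\hat D_{j,l}$ and $\hat D_{j+1,l}$, where each call uses fresh internal randomness. Put $\Theta_{-1}=0$. For $N\ge1$, define
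\[
\hat D_{j,N}(y,O,t)=\sum_{l=0}^{N-1}\big(\text{average of $8^{N-l}$ copies of }\Theta_l-\Theta_{l-1}\big).
\]
All copies are independent given $(y,O,t)$, and the two terms within one copy share $(u,\zeta,O')$.

Let $\|\cdot\|_2$ denote the root mean square of the Euclidean norm, and put $M_j=8^{S-j}M$. We claim that, for all $(y,O,t)$,
\begin{equation}\label{eq:mlp}
\|\hat D_{j,N}(y,O,t)-D_j(y,O,t)\|_2\le M_j2^{-N}.
\end{equation}
This is clear if $j=S$ or $N=0$. Otherwise, we use induction on $N$. The induction hypothesis and the Lipschitz bound for $D_{j+1}$ give, for $0\le l<N$,
\[
\|\Theta_l-\Theta\|_2\le M_{j+1}2^{-l}+\tfrac18M_j2^{-l}=\tfrac14M_j2^{-l}.
\]
The bound also holds for $l=-1$, because $\|\Theta\|\le M$. Hence $\|\Theta_l-\Theta_{l-1}\|_2\le\frac34M_j2^{-l}$. The mean of $\hat D_{j,N}$ telescopes to $\E\Theta_{N-1}$, so its bias is at most $\frac12M_j2^{-N}$. Its variance is at most
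\[
\sum_{l<N}8^{-(N-l)}\cdot\tfrac9{16}M_j^24^{-l}\le\tfrac9{16}M_j^24^{-N}.
\]
Since $\frac14+\frac9{16}<1$, this proves \eqref{eq:mlp}.

Evaluating $\hat D_{j,N}$ takes at most $48^N$ calls and terminal samples in total. This follows by induction from
\[
1+4\sum_{l<N}8^{N-l}48^l\le1+\tfrac45\,48^N\le48^N\qquad(N\ge1).
\]
Each Ornstein--Uhlenbeck path is needed only at finitely many times, which do not depend on the path. We draw its values on demand from their Gaussian conditional laws.

Finally, let $\hat Y_j$ follow \eqref{eq:forward} with $\hat D_{j,N}$ in place of $D_j$, using the same paths $O^j$ and the same shifts. By \eqref{eq:mlp},
\[
\|\hat Y_{j+1}-Y_{j+1}\|_2\le\tfrac98\|\hat Y_j-Y_j\|_2+8^SM2^{-N},
\]
so $\|\hat Y_S-Y_S\|_2\le S\,9^SM2^{-N}$. This is at most $\eps/2$ for some $N=O(S+\log(n/\eps))$. By Markov's inequality, $\hat y=\hat Y_S-\xi_S\one$ has the required property. The running time is polynomial in $48^N$ and $n$.\qed

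\section{Symmetric systems and the hard-core and Potts models}\label{sec:symmetric}

Theorem~\ref{thm:symmetric} is an immediate consequence of Theorem~\ref{thm:sampler} and the following result.

\begin{theorem}\label{thm:generic}
For all $\kappa\ge1$ and $\theta>0$ there is $\delta_*>0$ such that the following holds. For every local monotone system with at most $\kappa$ orbits there is $\delta\ge\delta_*$ such that all $h\in[-1,1]$ outside a set of measure at most $\theta$ are $\delta$-regular.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:generic}}

A pigeonhole argument will give a bounded range of distances that carries little covariance. We also need to control the covariance at all larger distances, and the next lemma does this.

\begin{lemma}\label{lem:far}
Let $-H\le a\le b\le H$ and $k\ge1$. The $(a,b)$-exploration from a site $v$ satisfies
\[
\int_a^b\chi_{k,\infty}(v,s)\,ds\le6Ak^2\,\Pr[\tau\ge k].
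\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $J=\lceil432\kappa/(c\theta)\rceil$ and $r_0=0$. For $0\le j<J$, set
\[
\delta_j=\min\Big\{\frac12,\ \frac{c\theta}{216\,\kappa\,\Delta^{r_j+1}}\Big\},
\]
choose an integer $k_j>r_j$ so large that
\begin{equation}\label{eq:choice}
18Ak_j^2\,C_0e^{-c\delta_jk_j/4}\le c\delta_j/12,
\end{equation}
and put $r_{j+1}=2k_j$. None of these numbers depends on the system. Let $\delta_*=\min_j\delta_j$.

Let $\mathcal U$ contain one site from each orbit. The quantities $m_u(s)$ and $\chi_{r,r'}(u,s)$ depend on $u$ only through its orbit. All covariances are nonnegative and the ranges $(r_j,2k_j]$ are disjoint. So, by Fact~\ref{fact:fkg}(iii),
\[
\sum_{j<J}\sum_{u\in\mathcal U}\int_\R\chi_{r_j,2k_j}(u,s)\,ds\le\sum_{u\in\mathcal U}\int_\R m_u'(s)\,ds\le\kappa .
\]
Fix an index $j$ whose term is at most $\kappa/J$, and write $r,\delta,k$ for $r_j,\delta_j,k_j$. Call $h\in[-2,2]$ \emph{good} if
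\[
\sum_{u\in\mathcal U}\big(m_u(h+3\delta)-m_u(h-3\delta)\big)\le\frac c{6\Delta^{r+1}}
\quad\text{and}\quad
\sum_{u\in\mathcal U}\int_{h-3\delta}^{h+3\delta}\chi_{r,2k}(u,s)\,ds\le\frac{c\delta}{12}.
\]
The integrals of the two left-hand sides over $h$ are at most $6\delta\kappa$ and $6\delta\kappa/J$. By Markov's inequality, the fields in $[-2,2]$ that are not good have measure at most
\[
\frac{36\,\delta\kappa\Delta^{r+1}}{c}+\frac{72\,\kappa}{cJ}\le\frac\theta3 .
\]

Thus, for all $h\in[-1,1]$ outside a set of measure at most $\theta$, the three fields $h-2\delta$, $h$ and $h+2\delta$ are good. Fix such an $h$. Apply Lemmas~\ref{lem:tail} and~\ref{lem:far} at each of the three fields, and use \eqref{eq:choice}. For every site $u$ we obtain
\[
\int_{h-3\delta}^{h+3\delta}\chi_{k,\infty}(u,s)\,ds\le\frac{c\delta}{12}.
\]
Since $\chi_{r,\infty}\le\chi_{r,2k}+\chi_{k,\infty}$ and $h$ is good, both \eqref{eq:R1} and \eqref{eq:R2} hold.
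\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
Let $W$ consist of the first $\min\{\tau,k\}$ revealed sites. It lies within distance $k$ of $v$ and does not depend on $s$. With the configurations of \eqref{eq:between},
\[
\chi_{k,\infty}(v,s)=\Var_s(x_v)\sum_{w:\,\dist(v,w)>k}\E[X^{1,s}_w-X^{0,s}_w]\le\E\sum_{w\notin W}\big(X^{1,s}_w-X^{0,s}_w\big).
\]
For configurations $\eta^0,\eta^1$ on $W$, define
\[
L_{\eta^0,\eta^1}(s)=\log\sum_ye^{f(\eta^1,y)+s|y|}-\log\sum_ye^{f(\eta^0,y)+s|y|},
\]
where $y$ ranges over $\{0,1\}^{V\setminus W}$. We have $|L_{\eta^0,\eta^1}|\le Ak$. Given the inputs up to time $\min\{\tau,k\}$, the conditional mean of $\sum_{w\notin W}(X^{1,s}_w-X^{0,s}_w)$ is the derivative $L'_{\eta^0,\eta^1}(s)$, evaluated at $\eta^i=X^{i,s}_W$.

If $\tau<k$, this derivative is zero by (L1). In any case, $X^{0,s}_W$ and $X^{1,s}_W$ are increasing in $s$. So $[a,b]$ splits into at most $2k+1$ intervals on which both are constant. On each interval, the derivative integrates to at most $2Ak$. Its integral over $[a,b]$ is therefore at most $2Ak(2k+1)\,\ind(\tau\ge k)$, and taking expectations proves the lemma.
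\end{proof}

\subsection{Proof of Corollary~\ref{cor:models}}\label{sec:models}

\emph{The hard-core model.} Take $L$ as the set of sites, and join two sites if they have a common neighbor in $R$. The marginal distribution on $L$ has potential
\[
f(x)=|x|\log\lambda_L+\log(1+\lambda_R)\cdot\#\{u\in R:\ u\text{ has no neighbor in }x\}.
\]
Each indicator in the second term is a product of factors $1-x_v$, and is thus supermodular. So this is a monotone Markov random field of degree at most $d^2$, whose strength is bounded on $\mathcal P$. A sample on $L$ is completed by occupying each unblocked vertex of $R$ independently with probability $\lambda_R/(1+\lambda_R)$.

The graph is connected, so an automorphism that maps one vertex of $L$ into $L$ preserves both sides. Hence there is a single orbit. The field $h$ multiplies $\lambda_L$ by $e^h$. Part (i) now follows from Theorems~\ref{thm:generic} and~\ref{thm:sampler}, applied on finitely many intervals of $\log\lambda_L$ for each $\lambda_R$, together with Fubini's theorem.

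\medskip\noindent
\emph{The Potts model.} Add a \emph{ghost} vertex joined to every vertex. The sites are the edges of the enlarged graph, and two sites are adjacent if they share an endpoint other than the ghost. This gives degree at most $2d$ and at most $d+1$ orbits. Let $w_e=e^\beta-1$ for original edges and $w_e=e^B-1$ for ghost edges. Put
\[
f(x)=\mathrm{comp}(x)\log q+\sum_ex_e\log w_e,
\]
where $\mathrm{comp}(x)$ is the number of connected components of the spanning subgraph with edge set $x$. This is the random-cluster model. It is monotone, and its strength is bounded on $\mathcal P$. Given a sample $x$, assign color $1$ to the component of the ghost and independent uniform colors to the other components. The result is a sample of the Potts model~\cite{ES}.

The field $h$ multiplies both edge weights by $e^h$. In the coordinates $(\log(e^\beta-1),\log(e^B-1))$, it therefore moves the parameters along lines of slope one. Part (ii) follows as above from Fubini's theorem and the next lemma.

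\begin{lemma}
This system is local with $c=\alpha/(16(d+1))$.
\end{lemma}

\begin{proof}
Call a revealed edge \emph{open} if it has spin $1$ in $X^-$. A \emph{cluster} is a component of the graph formed by the original vertices and the open original edges. A cluster is \emph{active} if it contains an endpoint of a disagreement, has no open ghost edge, and has an unrevealed incident edge. While there is an active cluster, the rule chooses in it a vertex with an unrevealed incident edge. It reveals the ghost edge of that vertex if this edge is still unrevealed, and another incident edge otherwise. The chosen vertex is an endpoint of a revealed edge, so this is a valid search rule.

When the rule stops, every cluster that meets a disagreement either has an open ghost edge or has no unrevealed incident edge. Contract the open edges, and delete the revealed edges that have spin $0$ in $X^+$. In the resulting multigraph, the disagreements and the unrevealed edges have no common endpoint except possibly the ghost. The number of components is thus a function of the spins on the first set plus a function of the spins on the second. This proves (L1).

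For (L2) we may assume that $k\ge2d+4$, since otherwise the required bound exceeds $1$. Suppose that $\tau\ge k$. Each of $v_2,\dots,v_k$ is incident to a vertex whose ghost edge is among $v_1,\dots,v_k$. So the number of ghost edges among $v_2,\dots,v_k$ is at least
\[
k'=\Big\lceil\frac{k-1}{d+1}\Big\rceil-1\ge\frac{k}{2(d+1)}.
\]
Each of them is open with conditional probability at least $\alpha$. By the Chernoff bound, the probability that $k'$ such trials take place and that fewer than $\alpha k'/2$ of them succeed is at most $e^{-\alpha k'/8}\le e^{-ck}$.

Each success connects some endpoint of a disagreement to the ghost, by open edges, for the first time. So the number of successes is at most twice the number of disagreements. Outside the exceptional event, there are therefore at least $\alpha k'/4\ge ck$ disagreements among $v_1,\dots,v_k$.
\end{proof}

\end{document}
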